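\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}{Definition}

\begin{document}
\title[Nonradial NLW in the critical Sobolev space]{Global well-posedness and high-frequency scattering for the defocusing intercritical NLW with nonradial initial data in the critical Sobolev space}
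\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nonlinear wave equation, critical regularity, energy flux, Morawetz estimates, bilinear restriction}

\begin{abstract}
We prove that the defocusing wave equation with nonlinearity $|u|^{p-1}u$ in dimension $d\ge4$ is globally well-posed for all data in the critical space $\dot H^{s_p}\times\dot H^{s_p-1}$ when $\frac{p+1}{2p+1}<s_p<1$, and that the solution scatters above every fixed frequency. No symmetry, smallness or a priori bound is assumed. The range contains $s_p\ge\frac35$ for $d=4,5$ and $s_p\geq\frac23$ for every $d\geq 4$. The proof combines weighted estimates derived from the energy flux and from bilinear cone restriction, a Morawetz inequality that is quadratic in the time-integrated stress tensor, and a gain of almost half a derivative near the zero set of the solution.
\end{abstract}
\maketitle

\section{Introduction}

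We study real solutions of the defocusing equation
\begin{equation}\label{NLW}
\left\{\begin{aligned}
&\pa_{tt}u-\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad (t,x)\in\R\times\R^d,\\
&(u(0),\pa_tu(0))=(u_0,u_1).
\end{aligned}\right.
\end{equation}
The rescaling $u^{[\lambda]}(t,x)=\lambda^{\frac2{p-1}}u(\lambda t,\lambda x)$ maps solutions to solutions. It preserves the norm of the data in $\cH^{s}=\dot H^s\times\dot H^{s-1}(\R^d)$ exactly when $s=s_p:=\frac d2-\frac2{p-1}$. The conserved energy
\[
E(u(t))=\int_{\R^d}\frac12|\nabla_{t,x}u|^2+\frac1{p+1}|u|^{p+1}\,dx
\]
is scale invariant if $s_p=1$. The equation is conformally invariant if $s_p=\frac12$, and it is called intercritical if $\frac12<s_p<1$.

For $\frac12\le s_p<1$, Lindblad and Sogge \cite{LS} established local well-posedness in $\cH^{s_p}$ and scattering for small data. All solutions in this space are expected to be global and to scatter. The difficulty is that their energy is in general infinite, and no known conservation law controls the critical norm.

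For radial data the problem is solved. Dodson \cite{D1} first treated the cubic equation on $\R^3$ in a critical $L^1$-based Besov space, and Miao, Yang and Zhao \cite{MYZ} did the same for the conformal equation on $\R^5$. Dodson then reached all radial data in $\cH^{s_p}$, for $d=3$ in \cite{D2,D3} and for $d\ge4$ in \cite{D4,D5}. Du and Liu \cite{DL} added an inverse-square potential. These proofs split the solution into a small rough part and a part of finite energy. They control the interaction of the two by radial Sobolev or Strichartz inequalities and by Morawetz estimates centered at the origin.

Without symmetry, Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved scattering for $d=3$, $3<p<5$, assuming that the critical norm stays bounded. Dodson \cite{D6} obtained global solutions in the same range for data in an $L^1$-based critical Besov space. Bourgain's Fourier truncation \cite{Bo} gives global solutions at regularities strictly above $s_p$; see \cite{KPV}. The unconditional large-data results in $\cH^{s_p}$, $\frac12\le s_p<1$, that we know in the published literature all require radial symmetry.

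Write $\vec u=(u,\pa_tu)$. Let $S(t)(u_0,u_1)$ be the free wave with data $(u_0,u_1)$, and put $\vec S=(S,\pa_tS)$. From now on
\[
s=s_p,\qquad \sigma=2s-1,\qquad q=\frac{2(d+1)}{d-1},\qquad r=\frac{(d+1)(p-1)}2 .
\]
Solutions are understood as in Definition \ref{def-sol}, and $P_M$, $P_{>M}$ are the spatial Littlewood--Paley operators. We prove the following.

\begin{theorem}\label{main}
Let $d\ge4$ and
\begin{equation}\label{range}
\frac{p+1}{2p+1}<s_p<1 .
\end{equation}
For every $(u_0,u_1)\in\cH^{s_p}$, problem \eqref{NLW} has a unique global solution. On each compact interval $J$, the solution depends continuously on the data in $C(J;\cH^{s_p})\cap L^r(J\times\R^d)$. Moreover, for every dyadic $N>0$,
\[
\sup_{t\in\R}\|P_{>N}\vec u(t)\|_{\cH^{s_p}}+\|P_{>N}u\|_{L^r(\R\times\R^d)}<\infty,
\]
and $\vec S(-t)P_{>N}\vec u(t)$ converges in $\cH^{s_p}$ as $t\to\pm\infty$.
\end{theorem}

\begin{remark}
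1. For $d=4$, condition \eqref{range} reads $1+\sqrt2<p<3$, and the intercritical range is $\frac73<p<3$. For $d=5$ it reads $\frac{13+\sqrt{393}}{16}=2.051\ldots<p<\frac73$, and the intercritical range is $2<p<\frac73$.

2. The theorem falls short of the full conjecture. It does not cover $d=3$, nor $\frac12\le s_p\le\frac{p+1}{2p+1}$, and so it excludes the conformal equation of \cite{MYZ}. We also do not prove that the bounds are uniform as $N\to0$, which scattering of $u$ itself would require.

3. Radial Sobolev inequalities are replaced by the energy flux. The wave kernel concentrates near a light cone, and the flux bounds $|u|^{p+1}$ on every such cone. This gives a global $TT^*$ estimate with weight $|u|^{p-1}$; compare the Morrey-type conditions of Ruiz and Vega \cite{RV}. At low frequencies we refine it by Wolff's theorem \cite{Wo}, following the bilinear method of \cite{TVV} and its weighted form in \cite{Er}.

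4. The equal-time interaction Morawetz identity of \cite{CKSTT} has no sign for wave equations; see \cite{GV3}. We therefore integrate the stress tensor in time before pairing it with itself. The resulting inequality is modelled on Serre's determinant estimate \cite{Se} in two dimensions, averaged over planes. Our tensor need not be positive, and $d\ge4$ gives the additional terms the right sign.

5. After rescaling, our spacetime bounds at frequency $M\ll1$ lose a factor that is $M^{-1/(2\sigma)}$ near the threshold. The transfer from frequency $M$ to frequency one gains almost $M^{p+1/2}$. The extra half derivative is known for composition operators \cite{BM,Ka}, and we prove a pointwise version suited to weights. Condition \eqref{range} says that $\frac1{2\sigma}<p+\frac12$.
\end{remark}

We now describe the proof. Define
\[
\|(u_0,u_1)\|_*^2=\sum_M\min(1,M)^{\frac{1-\sigma}{p+1}}\|P_M(u_0,u_1)\|_{\cH^s}^2 .
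\]
For any datum in $\cH^s$, this norm decreases to zero under rescaling by $\lambda=2^{-k}$, $k\to\infty$. With $y_M(t)=\vec S(-t)P_M\vec u(t)$, let
\[
\|u\|_{V_M}=\|P_Mu\|_{L^q(\R^{1+d})}+\|y_M(0)\|_{\cH^{1/2}}+\sup_{t_0<\dots<t_n}\Big(\sum_j\|y_M(t_{j+1})-y_M(t_j)\|_{\cH^{1/2}}^2\Big)^{1/2}.
\]
Theorem \ref{main} is deduced from an a priori estimate in which the critical norm of the data may be arbitrarily large.

\begin{proposition}\label{apriori}
Assume $d\ge4$ and \eqref{range}. There is $\ep_0>0$ such that every solution with $C_c^\infty$ data and $\|\vec u(0)\|_*\le\ep_0$ satisfies
\begin{align}
\|u\|_{(L^{p+1}\cap L^r)([-T,T]\times\R^d)}&\les1+T,\label{ap1}\\
\|u\|_{V_M}&\les M^{-4}\qquad(M\le1),\label{ap2}\\
M^{\frac\sigma2}\|u\|_{V_M}&\les M^{-\frac\sigma4}+\sum_{L>1}\min\Big(\frac LM,\frac ML\Big)^{\frac\sigma4}\|P_L\vec u(0)\|_{\cH^s}\qquad(M>1).\label{ap3}
\end{align}
\end{proposition}

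To prove it we write $u=w+v$, where $w$ contains the spacetime frequencies $\les1$. Flux and Morawetz bounds for $w$ give estimates at all frequencies on the whole time axis. These estimates in turn show that $w$ nearly obeys the conservation laws, and so they reproduce the flux and Morawetz bounds. The combination of an almost conserved energy \cite{CKSTT} with long-time estimates follows Dodson \cite{D7}. For the cubic Schr\"odinger equation, Su and Zhao \cite{SZ} also control high frequencies by the low-frequency energy, using positive weights with small Fourier support.

Section \ref{tools} contains the linear estimates and the standard theory. Section \ref{decomp} introduces $w$ and $v$ and proves the long-time estimates. Section \ref{global} derives Theorem \ref{main} from Proposition \ref{apriori}, whose proof is completed in Section \ref{flux}.

We use the following notation. We write $z=(t,x)$, $\pa=\nabla_{t,x}$, $\Box=\pa_{tt}-\Delta$, and $\zeta=(\xi_0,\xi)$ for the variable dual to $z$. The spectrum of a function is the support of its Fourier transform. Frequency parameters range over $2^{\mathbb Z}$. For functions of $z$, $\|\cdot\|_a$ is the norm of $L^a(\R^{1+d})$, and $a'$ is the conjugate exponent. Constants in $\les$ and $\sim$ depend only on $d$, $p$ and fixed cutoffs. We always assume $d\geq4$ and \eqref{range}. Then
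\begin{equation}\label{exps}
0<\sigma<1,\qquad \frac{2(p+1)}{p-1}=d+1-\sigma,\qquad q<p+1<pq'<r<\frac{2(d+1)}{d-2},\qquad p<3.
\end{equation}

\section{Basic tools and linear estimates for the wave equation}\label{tools}

\subsection{Tools from harmonic analysis}
Let $\varphi$ be smooth, equal to $1$ on $[0,1]$ and zero on $[2,\infty)$. The operators $P_{\le M}$ and $\Pi_M$ have the symbols $\varphi(|\xi|/M)$ and $\varphi(|\xi|/M)\varphi(|\xi_0|/4M)$, respectively. We put
\[
P_M=P_{\le M}-P_{\le M/2},\qquad P_{>M}=1-P_{\le M},\qquad u_M=(\Pi_M-\Pi_{M/2})u .
\]
Thus $u_M$ has spectrum in $|\zeta|\sim M$. From here on $u_1$ denotes this piece with $M=1$, and the data are written $\vec u(0)$.

Let $\omega_K(z)=K^{d+1}(1+K|z|)^{-d-2}$. Then $\omega_K*\omega_K\sim\omega_K$. Any function $\omega_K*|g|$ is \emph{slowly varying at scale $1/K$}, meaning that its values at points a distance $O(1/K)$ apart are comparable. If $g$ is bounded with spectrum in $|\zeta|\les K$, then
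\begin{equation}\label{major}
|\pa^jg|\les_j K^j\,\omega_K*|g| .
\end{equation}

Take smooth even probability densities on $\R^d$ and on $\R$, supported in the balls of radius $\frac12$. Let $A_M^x$, $A^t_M$ be the convolutions with their dilates to scale $1/M$, and set
\[
\cD_M^x=(1-A_M^x)^2,\qquad\cD^t_M=(1-A_M^t)^2,\qquad \cD_M=(\cD_M^x,\cD_M^t).
\]
Each component of $\cD_MF(z)$ is an integral of $F(z+h)-F(z)$ over $|h|\le1/M$ against a measure of mass $O(1)$, and
\begin{equation}\label{D4}
|\cD_MF(z)|\les M^{-4}\sup_{B(z,1/M)}|\pa^4F| .
\end{equation}
The two symbols are nonnegative. They are bounded below for $|\xi|\gtrsim M$ and $|\xi_0|\gtrsim M$, respectively. Hence a function $\phi$ with spectrum in $|\zeta|\sim M$ can be written as
\begin{equation}\label{Dinv}
\phi=(\cD^x_M+\cD_M^t)(k*\phi),\qquad\|k\|_1\les1 .
\end{equation}

Fix $b=\frac{2d+5}4$, so that $\frac{d+2}2<b<\frac{d+3}2$ and $b'>\frac{d+3}{d+1}$. We use Wolff's theorem in its Lorentz-rescaled form.

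\begin{lemma}[Bilinear cone estimate, \cite{Wo}; see \cite{TV} for the rescaling]
Let $\phi_1,\phi_2\in L^2(\R^d)$ have spectra in $|\xi|\sim1$, contained in two sectors of aperture $O(\vartheta)$ whose angular distance is $\sim\vartheta$. Put $\Phi_i=e^{\pm it|\nabla|}\phi_i$, with the same sign. Then
\begin{equation}\label{wolff}
\|\Phi_1\Phi_2\|_{b'}\les\vartheta^{\frac{d+1}b-2}\|\phi_1\|_{L^2}\|\phi_2\|_{L^2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{thin}
Let $\Omega\subset\R^{1+d}$ satisfy $|\Omega\cap(\R\times B)|\le\Theta\varrho^2$ for every ball $B\subset\R^d$, where $\varrho$ is the radius of $B$. If $\phi$ has spectrum in $|\xi|\sim M$ and $I$ is an interval of length $\tau$, then
\[
\int_{\Omega\cap(I\times\R^d)}|e^{\pm it|\nabla|}\phi|^2\,dz\les\tau\big(\Theta M^{\frac d2}\tau^{1-\frac d2}\big)^{\frac1b}\|\phi\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
We may take $M=1$, $I=[0,\tau]$, $\|\phi\|_{L^2}=1$ and the plus sign. Put $\Phi=e^{it|\nabla|}\phi$. If $\tau\le1$, then $\sum_Q\sup_{I\times Q}|\Phi|^2\les1$, the sum being over unit cubes. So the integral is $\les\min(\tau,\Theta)\le\tau(\Theta/\tau)^{1/b}$, which suffices because $d\ge4$.

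Let $\tau>1$. A Whitney decomposition of pairs of directions bounds $|\Phi|^2$ by a sum of terms $|\Phi_1\Phi_2|$. Here $\phi_1,\phi_2$ are the Fourier restrictions of $\phi$ to two sectors of a common dyadic aperture $\vartheta$, with $\tau^{-1/2}\les\vartheta\les1$. Both sectors lie within $O(\vartheta)$ of a direction $\mathbf e$, and each sector has $O(1)$ partners. They are separated by $\sim\vartheta$ unless $\vartheta\sim\tau^{-1/2}$. In that last case \eqref{wolff} still holds on $I\times\R^d$, since Bernstein's inequality gives the constant $\tau^{1/b'}\vartheta^{(d-1)/b}$.

Fix such a pair and let $\varrho=\vartheta\tau\gtrsim1/\vartheta$. Choose a Schwartz function $\eta$ with sufficiently small spectrum and $\sum_{k\in\mathbb Z^d}\eta(\cdot-k)=1$. Put
\[
\phi_{i,k}=\eta(x/\varrho-k)\phi_i,\qquad c_{i,k}=\|\langle x/\varrho-k\rangle^{d+1}\phi_{i,k}\|_{L^2}.
\]
Then $\sum_kc_{i,k}^2\les\|\phi_i\|^2_{L^2}$, and the spectra are enlarged only by a small multiple of $\vartheta$. We have
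\[
\Big(\frac{x+t\mathbf e}\varrho-k\Big)e^{it|\nabla|}=e^{it|\nabla|}\Big(\frac x\varrho-k+\frac t\tau a(D)\Big),\qquad a(\xi)=\frac{\mathbf e-\xi/|\xi|}\vartheta,
\]
and $|\nabla^la|\les\varrho^l$ on these spectra. So a monomial of degree at most $d+1$ in $(x+t\mathbf e)/\varrho-k$, multiplied by $e^{it|\nabla|}\phi_{i,k}$, is a polynomial in $t/\tau$. Its coefficients are free waves with no larger spectrum and with $L^2$ norm $O(c_{i,k})$. Apply \eqref{wolff} to them. On the tubes $T_j=\{t\in I,\ x+t\mathbf e\in\varrho(j+[0,1]^d)\}$ we obtain
\[
\|\Phi_1\Phi_2\|_{L^{b'}(T_j)}\les\vartheta^{\frac{d+1}b-2}\prod_{i=1,2}\sum_k\langle j-k\rangle^{-d-1}c_{i,k}.
\]
The spatial projection of $T_j$ is covered by $O(1/\vartheta)$ balls of radius $\varrho$, so $|\Omega\cap T_j|\les\Theta\tau^2\vartheta$. Use H\"older's inequality on each tube, and sum in $j$ and in the pairs. Since $b>\frac{d+2}2$, the integral is bounded by
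\[
\sum_{\vartheta\gtrsim\tau^{-1/2}}(\Theta\tau^2)^{\frac1b}\vartheta^{\frac{d+2}b-2}\les\tau(\Theta\tau^{1-\frac d2})^{\frac1b}.\qedhere
\]
\end{proof}

\subsection{Standard properties of the wave equation}
We need these Strichartz estimates \cite{LS}, valid on any time interval containing $0$:
\begin{gather}
\|u\|_q+\|\vec u\|_{L_t^\infty\cH^{1/2}}\les\|\vec u(0)\|_{\cH^{1/2}}+\|\Box u\|_{q'},\qquad\|S(t)\vec u(0)\|_r\les\|\vec u(0)\|_{\cH^s},\label{str}\\
\||\nabla|^{\frac12}u\|_q+\|u\|_{\frac{2(d+1)}{d-2}}\les\|\vec u(0)\|_{\cH^1}+\||\nabla|^{\frac12}\Box u\|_{q'}.\label{str1}
\end{gather}

\begin{definition}[Solution]\label{def-sol}
A solution on an interval $I\ni0$ is a function $u$ with $\vec u\in C(I;\cH^s)$ and $u\in L^r(J\times\R^d)$ for all compact $J\subset I$, which satisfies Duhamel's formula for \eqref{NLW}.
\end{definition}

We have $\dot H^s\subset L^{d(p-1)/2}$ and $\frac{d(p-1)}2<p+1$. So by \eqref{exps}, solutions and free waves in $\cH^s$ belong to $L^{pq'}(J\times\R^d)$. In particular $f(u)\in L^{q'}(J\times\R^d)$.

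\begin{lemma}\label{diff}
Let $u,\tilde u$ be solutions on a compact interval $J\ni0$, with norms at most $B$ in $(L^{p+1}\cap L^r)(J\times\R^d)$. Let $\vec y_0$ be the difference of their data, and $y=u-\tilde u-S(t)\vec y_0$. Then, on $J$,
\[
\|y\|_{q}+\|\vec y\|_{L^\infty_t\cH^{1/2}}\le C(B,J)\|\vec y_0\|_{\cH^s}.
\]
\end{lemma}

\begin{proof}
The left side is finite by \eqref{str}. On each subinterval, H\"older's inequality gives
\[
\|\Box y\|_{q'}\les(\|u\|_r+\|\tilde u\|_r)^{p-1}\|y\|_q+B^{p-1}\|S(t)\vec y_0\|_{pq'} .
\]
Divide $J$ into intervals on which the $L^r$ norms are small, and iterate \eqref{str}.
\end{proof}

For a Borel function $W\ge0$ and a function $w$ on $\R^{1+d}$, define
\[
\cF(W)=\sup_\psi\int_{\R^d}W(\psi(x),x)\,dx,\qquad
\cI(w)=\sup_{h\in\R^d}\iint\frac{|w(z)|^{p+1}|\pa w(z')|^2}{|x-x'-h|^2}\,dz\,dz',
\]
where $\psi$ ranges over the $1$-Lipschitz functions. By truncation, bounded $\psi$ give the same supremum. By Jensen's inequality, convolving $w$ with a kernel of bounded $L^1$ norm increases $\cF(|w|^{p+1})$ and $\cI(w)$ by at most a constant factor.

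\begin{lemma}\label{regular}
Data in $C_c^\infty$ give a global finite-energy solution with
\[
u\in L^q\cap L^r(\R^{1+d}),\quad\pa u\in L^q,\quad f(u),\,\pa f(u)\in L^{q'},\quad u\in L^{p+1}_xL^\infty_t,\quad\cI(u)<\infty .
\]
\end{lemma}

We call these solutions \emph{regular}. Only the finiteness of these norms will be used.

\begin{proof}
By \cite{GV1,GV2}, there is a global finite-energy solution whose Strichartz norms are locally finite, and $\int|u(t)|^{p+1}dx\le C_u\langle t\rangle^{-2}$. Thus $u\in L^{p+1}(\R^{1+d})$. The fractional chain rule \cite{CW} gives
\[
\||\nabla|^{\frac12}f(u)\|_{q'}\les\|u\|_r^{p-1}\||\nabla|^{\frac12}u\|_q .
\]
Interpolate $L^r$ between $L^{p+1}$ and $L^{2(d+1)/(d-2)}$. Energy conservation and a continuity argument then bound the left side of \eqref{str1} on any interval where the $L^{p+1}_{t,x}$ norm is small. Hence $u\in L^r(\R^{1+d})$.

Now $u$ and its spatial difference quotients solve linear equations with potentials bounded in $L^{(d+1)/2}$. By \eqref{str}, $u,\nabla u\in L^q$. It follows that $f(u),\nabla f(u)\in L^{q'}$, then $\pa_tu\in L^q$, and then $\pa_tf(u)\in L^{q'}$. Also $\int\sup_t|u|^{p+1}dx\les\|f(u)\|_{q'}\|\pa_tu\|_q$.

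Finally, we recall that $\||x|^{-1}e^{\pm it|\nabla|}\phi\|_2\les\|\phi\|_{\dot H^{1/2}}$; see \cite{BPST}. With the Christ--Kiselev lemma \cite{CK}, this gives $\sup_h\||x-h|^{-1}\pa u\|_2<\infty$. Therefore $\cI(u)<\infty$.
\end{proof}

\subsection{Weighted estimates from the flux}
Put $\gamma=1-\frac{d-2}{2b}=\frac9{4b}\in(0,1)$.

\begin{definition}
A Borel function $W\ge0$ is an \emph{$(M,\kappa)$-weight} if, for some $\tau_*>0$,
\begin{equation}\label{weight}
\int_{I\times\R^d}W|e^{\pm it|\nabla|}\phi|^2dz\le\kappa M\Big(\frac{|I|}{\tau_*}\Big)^\gamma\|\phi\|_{L^2}^2,\qquad\cF(W)\le\kappa M\Big(\frac{\tau_*}M\Big)^{\frac{d-1}2}
\end{equation}
for all intervals $I$ and all $\phi$ with spectrum in $M/2\le|\xi|\le2M$. Taking the supremum over all $\kappa$ and all such weights, we set
\[
\|\phi\|_{X_M}=\|\phi\|_q+\sup\kappa^{-\frac12}\|W^{\frac12}\phi\|_2,\qquad\|F\|_{X_M'}=\sup_{\|\phi\|_{X_M}\le1}\int|F\phi|\,dz .
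\]
\end{definition}

These norms are translation invariant and monotone in the absolute value. So convolution with a finite measure is bounded for both.

\begin{lemma}\label{lin}
Let $\mu$ be smooth and supported in $\frac12\le|\xi|\le2$, and let $T(t)=e^{\pm it|\nabla|}\mu(D/M)$. Then
\[
\|T(t)\phi\|_{X_M}\les M^{\frac12}\|\phi\|_{L^2},\qquad
\Big\|\int_0^tT(t-t')F(t')dt'\Big\|_{X_M}\les M\|F\|_{X'_M},
\]
and $\|\omega_M*F\|_{X_M}\les M^2\|F\|_{X'_M}$.
\end{lemma}

\begin{proof}
Let $W,W'$ be weights with parameters $(\kappa,\tau_*)$ and $(\kappa',\tau_*')$. We claim that
\begin{equation}\label{ret}
\Big\|W^{\frac12}\int_{t'<t}T(t-t')(W'^{\frac12}G)(t')dt'\Big\|_2\les M(\kappa\kappa')^{\frac12}\|G\|_2 .
\end{equation}
Put $\tau=(\tau_*\tau_*')^{1/2}$ and decompose $\{t'<t\}$ into dyadic Whitney squares. By the first condition in \eqref{weight}, the squares of side $\ell$ together give an operator of norm $\les M(\kappa\kappa')^{1/2}(\ell/\tau)^\gamma$. We sum this over $\ell\le\tau$.

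On the remaining squares $|t-t'|\gtrsim\tau$. By stationary phase, the kernel of $T$ satisfies
\[
|k(t,x)|\les M^d\langle Mt\rangle^{-\frac{d-1}2}\langle M(|t|-|x|)\rangle^{-2}.
\]
Foliating by the graphs $t=c\pm|x-x'|$, we obtain
\[
\int_{|t-t'|\gtrsim\tau}|k(z-z')|W(z)\,dz\les(M/\tau)^{\frac{d-1}2}\cF(W),
\]
and likewise for $W'$. Schur's test bounds this part of the operator by $(M/\tau)^{\frac{d-1}2}(\cF(W)\cF(W'))^{1/2}\le M(\kappa\kappa')^{1/2}$. This proves \eqref{ret}, and the same proof applies to $t'>t$.

The first estimate of the lemma now follows from $TT^*$ and \eqref{str}. Since $q'<2<q$, the Christ--Kiselev lemma gives the mixed estimates between weighted and Strichartz norms. Thus the retarded and advanced operators map $L^{q'}$ and $W^{1/2}L^2$ into $X_M$, with norms $O(M)$ and $O(M\kappa^{1/2})$. Duality gives the second estimate.

For the third, test the first estimate on a wave with $L^2$ norm one and size $\sim M^{d/2}$ on a ball $B(z,c/M)$. This gives $\int_{B(z,c/M)}W\les\kappa M^{1-d}$, and so $\omega_M*W\les\kappa M^2$. Together with Young's inequality, it follows that convolution with $\omega_M$ maps $L^2$ into $X_M$ with norm $O(M)$. Compose this map with its adjoint and use $\omega_M\les\omega_M*\omega_M$.
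\end{proof}

\begin{lemma}\label{level}
Let $m>0$, $\Lambda=m^\sigma/M$, and suppose that $\cF(\one_\Omega)\les m^{-(d+1-\sigma)}$.
\begin{enumerate}
\item The function $m^2\one_\Omega$ is an $(M,C\Lambda^{\frac2{d+1}})$-weight.
\item If also $\Lambda\ge1$ and $\Omega$ satisfies the hypothesis of Lemma \ref{thin} with $\Theta\les\Lambda^{-2}m^{2-d}M^{-1}$, then $m^2\one_\Omega$ is an $(M,C\Lambda^{-\frac5{16b}})$-weight.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tau_*=RM/m^2$. The flux condition in \eqref{weight} holds if $\kappa\gtrsim\Lambda R^{-(d-1)/2}$.

For (1), take $\kappa\sim R=\Lambda^{2/(d+1)}$. By conservation of the $L^2$ norm, the first condition in \eqref{weight} holds for all $\phi$, with exponent $1$ in place of $\gamma$. The proof of \eqref{ret} works for any positive exponent and any fixed annulus. With $W=W'$ and $\mu=1$ on $\frac12\le|\xi|\le2$, it yields the same condition with exponent $0$. Hence the condition holds with exponent $\gamma$.

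For (2), take $R=\Lambda^{3/4}$. Lemma \ref{thin} gives the first condition with $\kappa\sim\Lambda^{-2/b}R^\gamma=\Lambda^{-5/(16b)}$. The flux condition holds because $\Lambda R^{-(d-1)/2}\le\Lambda^{-1/8}\le\Lambda^{-5/(16b)}$.
\end{proof}

\begin{proposition}\label{freq}
Let $u$ be a regular solution and $f(u)=F+G$, with $F,G\in L^{q'}$. Then
\[
x_M:=\|u_M\|_{X_M}+\|u\|_{V_M}\les\|P_M\vec u(0)\|_{\cH^{1/2}}+\|\cD_MF\|_{X'_M}+\|G\|_{X'_M}.
\]
\end{proposition}

\begin{proof}
We have $P_MF=\mu(D/M)\cD_M^xF$ with $\mu$ as in Lemma \ref{lin}. That lemma and Duhamel's formula bound $\|P_Mu\|_{X_M}$. For disjoint intervals $I_j$ we have, since $q\ge2$,
\[
\Big\|\sum_j\one_{I_j}(t)T(t)\phi_j\Big\|_{X_M}\les M^{\frac12}\Big(\sum_j\|\phi_j\|_{L^2}^2\Big)^{\frac12}.
\]
By duality this bounds the variation in $\|u\|_{V_M}$.

Finally, the equation gives $u_M=P_Mu-(E_M-E_{M/2})f(u)$, where $E_M$ has the symbol
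\[
\varphi(|\xi|/M)\,\frac{1-\varphi(|\xi_0|/4M)}{\xi_0^2-|\xi|^2}.
\]
This symbol and all its derivatives are integrable, also after division by the symbol of $\cD^t_M$ or $\cD^t_{2M}$. By scaling, the corresponding kernels are $O(M^{-2}\omega_M)$. The last estimate of Lemma \ref{lin} finishes the proof.
\end{proof}

Taking first $F=0$ and then $G=0$, we see from Lemma \ref{regular} that
\begin{equation}\label{finite}
x_M\le C_u\min(1,M^{-1}).
\end{equation}

\section{Decomposition of the solution and long-time estimates}\label{decomp}

Let $u$ be a regular solution, and put
\[
w=\Pi_1u,\qquad v=u-w=\sum_{M>1}u_M,\qquad\cB(u)=\cF(|w|^{p+1})^{\frac12}+\cI(w)^{\frac14}+\|v\|_r .
\]
Throughout this section we assume that
\begin{equation}\label{boot}
\|\vec u(0)\|_*\le\ep\le\delta,\qquad\cB(u)\le\delta,
\end{equation}
where $\delta$ is small depending on $d$ and $p$. Since $\frac d2-\frac d{p+1}-s=\frac{1-\sigma}{p+1}$, Bernstein's inequality gives
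\begin{equation}\label{data}
\|P_{\le2}\vec u(0)\|_{\cH^1}+\|P_{\le2}u(0)\|_{L^{p+1}}\les\ep .
\end{equation}
Set $\nu=\frac{2(p-1)}{p+1}$. By \eqref{range} and $p-1>\frac4{d-1}$, we can fix $\alpha_0,\alpha$ with
\begin{equation}\label{alpha}
\max\Big(\frac1{2\sigma},\ \frac32+\frac1{d+1}\Big)<\alpha_0<\alpha<p+\frac12 .
\end{equation}

Let $U_L=\Pi_{\min(L,1)}u$, so that $U_L=w$ for $L\ge1$. For $K\le1$ define
\[
u_K^*=\omega_K*|u_K|,\qquad W_K=\big(c\,\delta^{-\frac2{p+1}}\omega_K*|w|\big)^{p-1},\qquad\rho_K(x)=\int\frac{W_K(z')^{\frac{p+1}{p-1}}}{|x-x'|^2}\,dz'.
\]
All three are slowly varying at scale $1/K$. Since $\|w\|_\infty\les\|w\|_{L^\infty_tL_x^{p+1}}\le\delta^{2/(p+1)}$, we can choose $c$ so that $W_K\le1$. Moreover $u_K^*\les\omega_K*|w|$ and $u^*_K\les K^{-1}\omega_K*|\pa w|$. By \eqref{boot} and Jensen's inequality,
\begin{equation}\label{WK}
\cF\big(W_K^{\frac{p+1}{p-1}}\big)\les1,\qquad(|U_K|+|U_{K/2}|+u_K^*)^{p-1}\les\delta^\nu W_K,\qquad\|\rho_K^{\frac12}u_K^*\|_2\les\frac\delta K .
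\end{equation}

\subsection{The potential generated by the low frequencies}

\begin{lemma}\label{split}
Let $K\le1$. For every $M$,
\begin{equation}\label{s0}
\|W_K^{\frac12}\phi\|_2\les M^{-\frac1{d+1}}\|\phi\|_{X_M}.
\end{equation}
If $M\le1$, then
\begin{align}
\|W_K^{\frac12}\phi\|_2&\les\|\phi\|_{X_M}+M^{1-\alpha_0}\|\rho_K^{\frac12}\phi\|_2,\label{s1}\\
\|W_K\phi\|_{X'_M}&\les\|W_K^{\frac12}\phi\|_2+M^{1-\alpha_0}\|\rho_K^{\frac12}\phi\|_2.\label{s2}
\end{align}
\end{lemma}

\begin{proof}
For dyadic $m\le1$, let $\Omega_m=\{m^2/4<W_K\le m^2\}$ and $\Lambda_m=m^\sigma/M$. By \eqref{exps} and \eqref{WK}, Lemma \ref{level}(1) applies to $\Omega_m$. Summing in $m$ proves \eqref{s0}.

When $\Lambda_m>1$, put
\[
\theta_m=\Lambda_m^{-2}m^{3-\sigma}M^{-1},\qquad\Omega_m^\flat=\Omega_m\cap\{\rho_K>\theta_m\}.
\]
If a ball $B\subset\R^d$ of radius $\varrho$ contains a point where $\rho_K\le\theta_m$, then
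\[
m^{d+1-\sigma}|\Omega_m\cap(\R\times B)|\les\theta_m\varrho^2.
\]
So Lemma \ref{level}(2) applies to $\Omega_m\setminus\Omega_m^\flat$. Let $\Omega$ be the complement of $\bigcup_m\Omega_m^\flat$. Then
\begin{equation}\label{good}
\|\one_\Omega W_K^{\frac12}\phi\|_2^2\les\Big(\sum_{\Lambda_m\le1}\Lambda_m^{\frac2{d+1}}+\sum_{\Lambda_m>1}\Lambda_m^{-\frac5{16b}}\Big)\|\phi\|_{X_M}^2\les\|\phi\|_{X_M}^2 .
\end{equation}
On $\Omega_m^\flat$ we have $W_K\le m^2\rho_K/\theta_m=\Lambda_m^3m^{-1}M^2\rho_K$. Therefore
\begin{equation}\label{bad}
\sum_{\Lambda_m>1}\Lambda_m^{\frac1{d+1}}\|\one_{\Omega^\flat_m}W_K^{\frac12}\phi\|_2\le M\|\rho_K^{\frac12}\phi\|_2\sum_{M^{1/\sigma}<m\le1}\Lambda_m^{\frac32+\frac1{d+1}}m^{-\frac12}.
\end{equation}
The last sum is a geometric progression with $O(\log(2/M))$ terms. Its end terms are $O(M^{-\frac1{2\sigma}})$ and $O(M^{-\frac32-\frac1{d+1}})$, so it is $O(M^{-\alpha_0})$ by \eqref{alpha}.

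Now \eqref{s1} follows from \eqref{good} and \eqref{bad}. For \eqref{s2}, pair $W_K\phi$ with a test function in $X_M$ and use Cauchy--Schwarz on each set. Estimate the test function by \eqref{good} on $\Omega$ and by Lemma \ref{level}(1) on $\Omega_m^\flat$, and then apply \eqref{bad}.
\end{proof}

\subsection{The nonlinearity near the zero set}
We write $\beta_K$ for any nonnegative function whose mean square on every cube of side $1/K$ is $O(1)$. It may change from line to line. Note that
\begin{equation}\label{beta}
\|\beta_KH\|_2\les\|H\|_2\quad\text{if $H\geq 0$ is slowly varying at scale $1/K$.}
\end{equation}
For every dyadic $L$ put
\[
D_L=\sum_{K\le\min(L,1)}K^2u_K^*,\qquad o_L=L^{-1}|\pa U_L|+L^{-2}D_L .
\]
By \eqref{major}, on the ball $B(z,1/L)$ we have
\begin{equation}\label{der}
|\pa^jU_L|\les L^{j-2}D_L(z)\quad(2\le j\le4),\qquad|\pa^j(U_L-U_{L/2})|\les L^{j-2}D_L(z)\quad(0\le j\le4).
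\end{equation}
Thus $o_L(z)$ controls the oscillation of $U_L$ on this ball. Call $z$ \emph{$L$-nodal} if $|U_L(z)|\le C_0o_L(z)$. We fix $C_0$ so large that, if $z$ is not $L$-nodal, both $U_L$ and $U_{L/2}$ differ from $U_L(z)$ by at most $\frac12|U_L(z)|$ on $B(z,1/L)$. Let $Z_L=o_L^p$ at $L$-nodal points, and $Z_L=0$ elsewhere.

\begin{lemma}\label{nodal}
For every $L$,
\[
Z_L\les\delta^\nu\sum_{K\le\min(L,1)}(K/L)^\alpha\beta_KW_Ku_K^*.
\]
\end{lemma}

\begin{proof}
Define $\eta\in(0,1)$ by $\alpha=p(1-\eta)+\frac12$, and let $c_0>0$ be small. Let $z$ be $L$-nodal with $B=Lo_L(z)>0$. Let $J=J(z)$ be the largest dyadic $J\le L$ such that
\begin{equation}\label{stop}
D_J(z)\ge c_0(J/L)^\eta JB .
\end{equation}
Such a $J$ exists. Otherwise, since $U_J\to0$ in $C^1$ as $J\to0$, telescoping and \eqref{der} would give $B\les\sum_{J\le L}D_J(z)/J\les c_0B$.

If $J<H\le L$, maximality and \eqref{der} give, at the point $z$,
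\begin{equation}\label{stable}
|\pa U_L|\ge B/2,\qquad H|U_L-U_H|+|\pa U_L-\pa U_H|+D_H/H\les c_0B .
\end{equation}

Let $A_J=\{z:J(z)=J\}$. We claim that $A_J$ has density $O(J/L)$ in each cube of side $1/J$. We may assume $J<L$. Split $A_J$ into $d+1$ classes according to the index $i$ of a largest component of $\pa U_L$. Suppose that $z$ and $z'=z+he_i$ both lie in class $i$, with $C_1/L\le|h|\le1/(2J)$. By symmetry we may assume $o_L(z')\le o_L(z)$. Choose the dyadic $H$ with $\frac12<H|h|\le1$; then $J<H\le L$. Expand $U_H$ at $z$ by Taylor's formula, and use \eqref{der} and \eqref{stable} at both points. This gives
\[
\frac{|h|B}{2\sqrt{d+1}}\le|h\,\pa_iU_L(z)|\le|U_L(z)|+|U_L(z')|+Cc_0B|h|\le\Big(\frac{2C_0}{C_1}+Cc_0\Big)|h|B .
\]
This is impossible when $c_0$ is small and $C_1$ is large. So class $i$ meets each segment of length $1/(2J)$ parallel to $e_i$ in a set of measure at most $C_1/L$. Fubini's theorem proves the claim.

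On $A_J$, \eqref{stop} gives
\[
o_L\les(J/L)^{1-\eta}\sum_{K\le\min(J,1)}(K/J)^2u_K^*.
\]
By H\"older's inequality and \eqref{WK},
\[
Z_L\les\delta^\nu\sum_{K\le\min(L,1)}W_Ku_K^*\sum_{K\le J\le L}(J/L)^{p(1-\eta)}(K/J)^{p(2-\eta)}\one_{A_J}.
\]
By the claim, the root mean square of the inner sum on a cube of side $1/K$ is
\[
\les\sum_{K\le J\le L}(J/L)^\alpha(K/J)^{p(2-\eta)}\les(K/L)^\alpha,
\]
because $p(2-\eta)>\alpha$.
\end{proof}

\begin{lemma}\label{smooth}
For every $M$,
\[
|\cD_Mf(U_M)|\les\delta^\nu\sum_{K\le\min(M,1)}(K/M)^\alpha\beta_KW_Ku_K^*.
\]
\end{lemma}

\begin{proof}
Put $G_L=f(U_L)-f(U_{L/2})$. It vanishes for $L>1$, and equals $u_L\int_0^1f'(U_L-\theta u_L)d\theta$ for $L\le1$. If $z$ is not $L$-nodal, the arguments of $f$ and $f'$ are comparable to $U_L(z)$ on $B(z,1/L)$. Their derivatives of order $j\le4$ are $O(L^j|U_L(z)|)$. Hence on that ball
\begin{equation}\label{nonnodal}
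|\pa^4f(U_L)|\les L^4|U_L(z)|^p,\qquad|\pa^4G_L|\les L^4\delta^\nu W_L(z)u_L^*(z)\quad(L\le1).
\end{equation}

If $z$ is $M$-nodal, then $|U_M|\les o_M(z)$ on $B(z,1/M)$, and so $|\cD_Mf(U_M)(z)|\les Z_M(z)$. Otherwise, let $L_0<M$ be the largest scale below $M$ at which $z$ is nodal. Write
\[
f(U_M)=f(U_{2L_0})+\sum_{2L_0<L\le M}G_L,
\]
and note that $|U_{2L_0}(z)|\le2|U_{L_0}(z)|\les o_{L_0}(z)$. If there is no such scale, write $f(U_M)=\sum_{L\le M}G_L$. In all cases, \eqref{D4} and \eqref{nonnodal} give
\[
|\cD_Mf(U_M)|\les\sum_{L\le M}(L/M)^4Z_L+\delta^\nu\sum_{L\le\min(M,1)}(L/M)^4W_Lu_L^*.
\]
Insert Lemma \ref{nodal} and sum in $L$, using $\alpha<4$.
\end{proof}

\subsection{The long-time estimates}
Define the translation invariant norms
\[
\|\phi\|_Y=\|\phi\|_q+\sup_{K\le1,\ h\in\R^{1+d}}\|W_K^{\frac12}\phi(\cdot+h)\|_2,\qquad\|F\|_{Y'}=\sup_{\|\phi\|_Y\le1}\int|F\phi|\,dz .
\]
By \eqref{s0},
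\begin{equation}\label{XY}
\|\phi\|_Y\les(1+M^{-\frac1{d+1}})\|\phi\|_{X_M},\qquad\|F\|_{X'_M}\les(1+M^{-\frac1{d+1}})\|F\|_{Y'}.
\end{equation}
Let $V=(|w|+|v|)^{p-1}\les\delta^\nu W_1+|v|^{p-1}$. Since $\frac{p-1}r+\frac2q=1$ and $\nu\le p-1$,
\begin{equation}\label{Vphi}
\|V\phi\|_{Y'}\les\delta^\nu\|\phi\|_Y,
\end{equation}
and the same holds for the translates of $V$.

\begin{proposition}\label{long}
Assume \eqref{boot}. Then
\begin{equation}\label{xy}
\mathbf x:=\sup_{M\le1}M^{\alpha_0}x_M\les\ep+\delta^{1+\nu},\qquad\mathbf y:=\Big(\sum_{M>1}M^\sigma x_M^2\Big)^{\frac12}\les\ep+\delta^{1+\nu},
\end{equation}
and \eqref{ap1}--\eqref{ap3} hold. Moreover $\|v\|_r+\|v\|_Y\les\ep+\delta^{1+\nu}$, and
\begin{equation}\label{src}
\|Z_1\|_{Y'}+\|Vv\|_{Y'}+\sup_{M\ge1}M^\alpha\|\cD_Mf(w)\|_{Y'}\les\delta^{1+\nu}.
\end{equation}
\end{proposition}

\begin{proof}
Both $\mathbf x$ and $\mathbf y$ are finite by \eqref{finite}. By \eqref{XY}, $\|v\|_Y\les\sum_{L>1}x_L\les\mathbf y$. The spacetime Bernstein inequality gives $\|u_M\|_r\les M^{\sigma/2}\|u_M\|_q$, so $\|v\|_r\les\mathbf y$ by Littlewood--Paley theory. Next, \eqref{s1} with $M=K$, together with \eqref{WK} and \eqref{beta}, gives
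\begin{equation}\label{bK}
\|W_K^{\frac12}\beta_Ku_K^*\|_2\les K^{-\alpha_0}(\mathbf x+\delta).
\end{equation}

\emph{Low frequencies.} Let $M\le1$, and apply Proposition \ref{freq} with $F=f(U_M)$. By \eqref{WK},
\[
|f(u)-F|\les\delta^\nu\sum_{M<K\le1}W_Ku_K^*+V|v| .
\]
Lemma \ref{smooth}, \eqref{data}, \eqref{s2}, \eqref{XY} and \eqref{bK} now yield
\[
x_M\les\ep M^{-\frac12}+\delta^\nu\sum_{K\le1}\min\Big(1,\frac KM\Big)^\alpha\Big(\frac{\mathbf x+\delta}{K^{\alpha_0}}+\frac{\delta M^{1-\alpha_0}}K\Big)+\delta^\nu M^{-\frac1{d+1}}\mathbf y .
\]
Since $\alpha>\alpha_0>1$, it follows that
\begin{equation}\label{xest}
\mathbf x\les\ep+\delta^\nu(\mathbf x+\mathbf y+\delta).
\end{equation}

\emph{High frequencies.} By Lemmas \ref{nodal} and \ref{smooth} and by \eqref{bK},
\begin{equation}\label{src0}
\|Z_1\|_{Y'}+\sup_{M\ge1}M^\alpha\|\cD_Mf(w)\|_{Y'}\les\delta^\nu(\mathbf x+\delta).
\end{equation}
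Let $\Psi=f(w+v)-f(w)$. We claim that, for $|h|\le1$,
\begin{equation}\label{Psi}
|\Psi(z+h)-\Psi(z)|\les(V(z)+V(z+h))|v(z+h)-v(z)|+|h|\,(V|v|+Z_1)(z).
\end{equation}
The change in $v$ produces the first term. The change in $w$ produces at most
\[
C|h|\,o_1(z)\sup_a|f'(a+v(z))-f'(a)|,
\]
where $a$ lies between $w(z)$ and $w(z+h)$. If $z$ is not $1$-nodal, then $o_1\les|a|\sim|w(z)|$, and we use
\[
|a|\,|f'(a+v)-f'(a)|\les|v|(|a|+|v|)^{p-1}.
\]
If $z$ is $1$-nodal, then $|a|\les o_1$, and we use $o_1(o_1+|v|)^{p-1}\les o_1^p+|v|^p$. This proves \eqref{Psi}.

For $M>1$ and $|h|\le1/M$ we have $\|v(\cdot+h)-v\|_Y\les\sum_{L>1}\min(1,L/M)x_L$. Apply Proposition \ref{freq} with $F=f(u)=f(w)+\Psi$. By \eqref{XY}, \eqref{Vphi}, \eqref{src0} and \eqref{Psi}, the numbers $a_M=M^{\sigma/2}x_M$ satisfy
\begin{equation}\label{env}
a_M\les\|P_M\vec u(0)\|_{\cH^s}+\delta^\nu M^{-\frac12}(\mathbf x+\delta)+\delta^\nu\sum_{L>1}\min\Big(\frac LM,\frac ML\Big)^{\frac\sigma2}a_L .
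\end{equation}
Hence $\mathbf y\les\ep+\delta^\nu(\mathbf x+\mathbf y+\delta)$. With \eqref{xest}, this proves \eqref{xy} for small $\delta$, and \eqref{src} follows.

Estimate \eqref{ap2} is contained in \eqref{xy}. For \eqref{ap3}, multiply \eqref{env} by $\min(M/N,N/M)^{\sigma/4}$, sum in $M>1$, and absorb the last term. Finally, \eqref{ap1} holds because $w$ is bounded in $L_t^\infty(L^{p+1}\cap L^\infty)$ and $v$ is bounded in $L^q\cap L^r$.
\end{proof}

\section{Global well-posedness and scattering}\label{global}

In this section we take Proposition \ref{apriori} for granted.

\begin{proof}[Proof of Theorem \ref{main}]
Uniqueness follows from Lemma \ref{diff}. After a dyadic rescaling we may assume that $\|\vec u(0)\|_*<\ep_0$. Choose $C_c^\infty$ data that converge to $\vec u(0)$ in $\cH^s$ and satisfy the same inequality. Let $u^n$ be the corresponding regular solutions.

Interpolation between $L^q$ and $L^\infty$ gives
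\begin{equation}\label{Vr}
\|P_Mu^n\|_r+\|P_M\vec u^{\,n}\|_{L^\infty_t\cH^s}\les M^{\frac\sigma2}\|u^n\|_{V_M}.
\end{equation}
The data form a precompact subset of $\cH^s$. So \eqref{ap3} and the Littlewood--Paley inequality imply
\begin{equation}\label{tail}
\lim_{N\to\infty}\sup_n\big(\|P_{>N}u^n\|_r+\|P_{>N}\vec u^{\,n}\|_{L_t^\infty\cH^s}\big)=0 .
\end{equation}
Let $J\ni0$ be compact. By \eqref{ap1}, Lemma \ref{diff}, Bernstein's inequality and $s>\frac12$, the sequence $P_{\le N}u^n$ is Cauchy in $C(J;\cH^s)\cap L^r(J\times\R^d)$ for each $N$. By \eqref{tail}, so is $u^n$. In particular it converges in $L^{pq'}(J\times\R^d)$. The limit $u$ is therefore a global solution, and it inherits \eqref{ap1}--\eqref{ap3}. The same argument now applies to any convergent sequence of data in $\cH^s$, which gives continuous dependence.

The bounds for $P_{>N}u$ follow from \eqref{ap2}, \eqref{ap3} and \eqref{Vr}. Each $\vec S(-t)P_M\vec u(t)$ has finite $2$-variation, so it has limits as $t\to\pm\infty$. By \eqref{tail}, the sum over $M>N$ converges in $\cH^s$ uniformly in $t$. Hence it also has limits.
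\end{proof}

\section{Energy flux and spacetime estimates}\label{flux}

It remains to show that \eqref{boot} improves itself. In Subsections \ref{sub-err}--\ref{sub-mor} we assume \eqref{boot} and put $A=\ep^2+\delta^{2+\nu}$. The function $w$ is smooth and satisfies
\begin{equation}\label{weq}
\Box w+f(w)=\cN,\qquad\cN=(1-\Pi_1)f(u)-\big(f(u)-f(w)\big).
\end{equation}

\subsection{The error in the conservation laws}\label{sub-err}

\begin{lemma}\label{error}
Let $\chi\in L^\infty(\R^{1+d})$ have spectrum in $|\zeta|\le\frac18$. Let $\pa^a$ be the identity or a first-order derivative. Then
\[
\Big|\int\chi\,\cN\,\pa^aw\,dz\Big|\les\delta^{2+\nu}\|\chi\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $\|\chi\|_\infty=1$. All the integrals converge absolutely by Lemma \ref{regular}. The spectral condition gives
\[
\phi:=(1-\Pi_1)(\chi\pa^aw)=(1-\Pi_1)\big(\chi\pa^a(u_{1/2}+u_1)\big).
\]
So $\phi$ has spectrum in $|\zeta|\sim1$, and $\|\phi\|_Y\les\delta$. By \eqref{Dinv} and \eqref{src}, the first part of $\cN$ contributes
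\[
\Big|\int f(u)\phi\,dz\Big|\les(\|\cD_1f(w)\|_{Y'}+\|Vv\|_{Y'})\|\phi\|_Y\les\delta^{2+\nu}.
\]

For the second part write $f(u)-f(w)=f'(w)v+R$. The product $f'(w)\pa^aw$ equals $\pa^af(w)$ or $pf(w)$. For $M>1$, the function $\chi u_M$ has spectrum in $|\zeta|\sim M$. After an integration by parts, \eqref{Dinv} bounds the contribution of $f'(w)v$ by
\[
C\sum_{M>1}M\|\cD_Mf(w)\|_{Y'}\|u_M\|_Y\les\delta^{2+\nu}.
\]

Considering $|v|\le|w|/2$ and $|v|>|w|/2$ separately, we have $|R|\les V|v|$ and $|Rw|\les Vv^2$. At points that are not $1$-nodal, $|\pa^aw|\les|w|$. At $1$-nodal points, $|w|+|\pa w|\les o_1$. In both cases
\[
|R\,\pa^aw|\les|v|(V|v|+Z_1).
\]
The integral of the right side is $O(\delta^{2+\nu})$ by Proposition \ref{long}.
\end{proof}

Fix even Schwartz probability densities $g_0(t)$ and $g_1(x)$ with spectra in the balls of radius $\frac1{16}$ and with $g_0(0)>0$. Let $g(z)=g_0(t)g_1(x)$. By \eqref{major}, Jensen's inequality and $\omega_1\les\omega_1*g$,
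\begin{equation}\label{unmollify}
|w|^{p+1}\les\omega_1*g*|w|^{p+1},\qquad|\pa w|^2\les\omega_1*g*|\pa w|^2 .
\end{equation}
It therefore suffices to estimate the mollified densities.

\subsection{The energy flux}

\begin{proposition}\label{fluxprop}
We have $\sup_tE(w(t))+\cF(|w|^{p+1})\les A$.
\end{proposition}

\begin{proof}
We begin with a crude bound that grows in time. Bernstein's inequality gives $\|P_{\le1}f(u(t))\|_{L^2}\les\|u(t)\|^p_{L^{p+1}}$. Also $\|w(t)\|^p_{L^{p+1}}\le\delta^{1+\nu/2}$ and $\|v\|_{p+1}^p\les\delta^p\le\delta^{1+\nu/2}$. By \eqref{data} and Duhamel's formula,
\[
\|P_{\le1}\vec u(t)\|_{\cH^1}\les\langle t\rangle A^{1/2}.
\]
Integrating $P_{\le 1}\pa_tu$ in time gives $\|P_{\le1}u(t)\|_{L^{p+1}}\les\langle t\rangle^2A^{1/2}$. Since $w$ is the convolution in time of $P_{\le1}u$ with a Schwartz function, $E(w(t))\les\langle t\rangle^8A$.

Now put
\[
\mathsf e=g*\Big(\frac12|\pa w|^2+\frac{|w|^{p+1}}{p+1}\Big),\qquad\mathsf p=g*(w_t\nabla w).
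\]
The crude bound shows that $\int\mathsf e(0,x)dx\les A$. By \eqref{weq}, $\pa_t\mathsf e-\dv\mathsf p=g*(\cN w_t)$. Let $\psi$ be bounded and $1$-Lipschitz, and set $\chi=g*(\one_{0<t<\psi}-\one_{\psi<t<0})$. The divergence theorem and Lemma \ref{error} give
\[
\int(\mathsf e+\nabla\psi\cdot\mathsf p)(\psi(x),x)\,dx=\int\mathsf e(0,x)\,dx+\int\chi\,\cN w_t\,dz\les A .
\]
The integrand on the left is at least $\frac1{p+1}g*|w|^{p+1}$, and it equals $\mathsf e$ when $\psi$ is constant. We conclude by \eqref{unmollify}.
\end{proof}

\subsection{A Morawetz inequality for the time-integrated stress}\label{sub-mor}
For functions on $\R^d$ write
\[
\langle F,G\rangle=\iint\frac{F(x)G(x')}{|x-x'|^2}\,dx\,dx'.
\]
This form is positive definite and translation invariant. In this subsection, a prime on a function denotes its translate by one fixed, arbitrary vector.

\begin{lemma}\label{static}
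Let $\Sigma$ be a field of positive semidefinite symmetric matrices on $\R^d$, and let $G,n\ge0$. Suppose that they are smooth, with all derivatives in $L^1$. Put
\[
c_p=\tfrac12-\tfrac1{p+1},\qquad h=c_pG-\tfrac14\Delta n,\qquad\mathsf S=\Sigma+h\,\mathrm{Id}.
\]
If $\|\dv\mathsf S\|_{L^1}\les A$, then $\||x|^{-1}*G\|_{L^\infty}\les A$ and
\[
\langle G,\tr\Sigma'\rangle+\langle G,G'\rangle+|\langle G,h'\rangle|\les A^2 .
\]
\end{lemma}

\begin{proof}
Write $y=x-x'$, $\hat y=y/|y|$, $Q=\mathrm{Id}-\hat y\otimes\hat y$ and $\ell=\log|y|$. Testing $\dv\mathsf S$ against $\hat y$ gives the classical Morawetz estimate \cite{Mo}:
\begin{equation}\label{mor}
\sup_x\int\Big(\frac{\tr(Q\Sigma(x'))+(d-1)c_pG(x')}{|y|}+\frac{(d-1)(d-3)}4\frac{n(x')}{|y|^3}\Big)dx'\les A .
\end{equation}
This proves the first assertion. Since $|\Delta\nabla\ell|\les|y|^{-3}$, it also gives $\|\nabla\ell*h\|_{L^\infty}\les A$.

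For a matrix field $\mathsf T$, define
\[
\mathsf X[\mathsf T](x)=\int\frac{\hat y\tr\mathsf T(x')-\mathsf T(x')\hat y}{|y|}\,dx'=\int\frac{\hat y\tr(Q\mathsf T)-Q\mathsf T\hat y}{|y|}\,dx'.
\]
Testing $\dv\mathsf S$ against the bounded fields $\hat y_j\hat y$, $1\le j\le d$, gives
\[
\Big|\int\frac{\hat y\tr(Q\mathsf S)+Q\mathsf S\hat y}{|y|}\,dx'\Big|\les A .
\]
Adding the two integrals and using \eqref{mor}, we find
\[
\mathsf X[\mathsf S]=2\int\frac{\hat y\tr(Q\Sigma)}{|y|}\,dx'+2(d-1)\nabla\ell*h+O(A)=O(A).
\]
Since $\mathsf X[\mathsf S]=\mathsf X[\Sigma]+(d-1)\nabla\ell*h$, the field $\mathsf X=\mathsf X[\Sigma]+\nabla\ell*h$ is also $O(A)$. Therefore
\begin{equation}\label{pair}
\int\big(\mathsf S:\nabla\mathsf X'+\mathsf S':\nabla\mathsf X\big)\,dx\les A^2 .
\end{equation}

We compute the left side as an integral in $(x,x')$, with unprimed functions evaluated at $x$ and primed ones at $x'$. Let $a=\hat y\cdot\Sigma\hat y$ and $C=Q\Sigma Q$, and define $a',C'$ from $\Sigma'$ in the same way. Since $\nabla^2\ell=|y|^{-2}(\mathrm{Id}-2\hat y\otimes\hat y)$, the integrand of the first term is $|y|^{-2}$ times
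\begin{multline*}
(\tr C\tr C'-C:C')+(d-2)h(\tr\Sigma'+h')\\
+\big[a'\tr C-a\tr C'+h'(\tr\Sigma-2a)-h(\tr\Sigma'-2a')\big].
\end{multline*}
The square bracket cancels against the corresponding part of the second term. The first parenthesis is nonnegative, because $C$ and $C'$ are positive semidefinite. So \eqref{pair} implies
\begin{equation}\label{hh}
\langle h,\tr\Sigma'\rangle+\langle h',\tr\Sigma\rangle+2\langle h,h'\rangle\les A^2 .
\end{equation}
For $d\ge4$ the function $|x|^{-2}$ is superharmonic, and hence
\[
|x|^{-2}*h\ge c_p\,|x|^{-2}*G\ge0 .
\]
Thus the first two terms in \eqref{hh} are nonnegative. The zero translation gives $\langle h,h\rangle\les A^2$, and so $|\langle h,h'\rangle|\les A^2$. Returning to \eqref{hh}, we get $\langle G,\tr\Sigma'\rangle\les A^2$. Finally $c_p\langle G,G\rangle\le\langle G,h\rangle$, so $\langle G,G\rangle\les A^2$. Cauchy--Schwarz bounds the two remaining terms.
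\end{proof}

\begin{proposition}\label{morprop}
We have $\cI(w)\les A^2$.
\end{proposition}

\begin{proof}
Let $T$ be large and $\chi_T(t)=g_0(t/T)/g_0(0)$. For a function $F(t,x)$ write $\overline F=g_1*\int\chi_TF\,dt$. Put
\[
\Sigma=\overline{\nabla w\otimes\nabla w},\qquad G=\overline{|w|^{p+1}},\qquad n=\overline{w^2},
\]
and define $h$ and $\mathsf S$ as in Lemma \ref{static}. Equation \eqref{weq} implies
\begin{align*}
\tfrac12\Box(w^2)&=w_t^2-|\nabla w|^2-|w|^{p+1}+w\cN,\\
\pa_t(w_t\nabla w)&=\dv(\nabla w\otimes\nabla w)+\nabla\Big(\frac{w_t^2-|\nabla w|^2}2-\frac{|w|^{p+1}}{p+1}\Big)+\cN\nabla w .
\end{align*}
Set $R=\frac12g_1*\int(\pa_t^2\chi_T)w^2dt-\overline{w\cN}$. Averaging the two identities gives
\begin{align}
\overline{w_t^2}&=\tr\Sigma+2h+\tfrac2{p+1}G+R,\label{wt}\\
\dv\mathsf S&=-g_1*\int(\pa_t\chi_T)w_t\nabla w\,dt-\overline{\cN\nabla w}-\tfrac12\nabla R.\label{divS}
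\end{align}

For bounded $\phi(x)$, the functions $\chi_T\,(g_1*\phi)$ and $\chi_T\,(\nabla g_1*\phi)$ are admissible in Lemma \ref{error}. By duality,
\[
\|\overline{\cN\nabla w}\|_{L^1}+\|\nabla\overline{w\cN}\|_{L^1}\les A .
\]
By Proposition \ref{fluxprop}, the first term in \eqref{divS} has $L^1$ norm $O(A)$, and $\|w(t)\|_{L^2}\le\|w(0)\|_{L^2}+C|t|A^{1/2}$. Thus
\[
\int|\pa_t^2\chi_T|\,\|w\|_{L^2}\|\nabla w\|_{L^2}\,dt\les A+T^{-1}A^{\frac12}\|w(0)\|_{L^2}.
\]
So for all sufficiently large $T$ we have $\|\nabla R\|_{L^1}+\|\dv\mathsf S\|_{L^1}\les A$, and Lemma \ref{static} applies.

Since $(d-2)|x|^{-2}=\dv(x/|x|^2)$, we also have
\[
|\langle G,R'\rangle|\les\||x|^{-1}*G\|_{L^\infty}\|\nabla R\|_{L^1}\les A^2.
\]
By \eqref{wt} and Lemma \ref{static}, it follows that $\langle G,(\overline{|\pa w|^2})'\rangle\les A^2$, uniformly in the translation. Let $T\to\infty$ by Fatou's lemma, and remove the mollifiers by \eqref{unmollify}.
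\end{proof}

\subsection{Completion of the proof of Proposition \ref{apriori}}
By Propositions \ref{long}, \ref{fluxprop} and \ref{morprop}, there are constants $C_1,C_2\ge1$ such that \eqref{boot} implies
\begin{equation}\label{improve}
\cB(u)\le C_1(\ep+\delta^{1+\nu/2}),\qquad\cB(u^{[2]})\le C_2\delta .
\end{equation}
For the second bound, note that the low and high parts of $u^{[2]}$ are the rescalings of $\Pi_{1/2}w$ and $v+u_1$, and that $\|u_1\|_r\les x_1\les\delta$.

Let $u$ be regular with $\|\vec u(0)\|_*\le\ep_0$, and set $u^{(k)}=u^{[2^{-k}]}$ for $k\ge0$. The data of each $u^{(k)}$ obey the same bound. The quantities $\|u^{[\lambda]}\|^{p+1}_{L^{p+1}_xL^\infty_t}$ and $\cI(u^{[\lambda]})^{1/2}$ are finite by Lemma \ref{regular}, and both are proportional to $\lambda^{1-\sigma}$. Also $\|(1-\Pi_{2^k})u\|_r\to0$. Hence $\cB(u^{(k)})\to0$ as $k\to\infty$.

Suppose that $\cB(u^{(k+1)})\le2C_1\ep_0$. The second bound in \eqref{improve} gives $\cB(u^{(k)})\le2C_1C_2\ep_0$. The first bound then gives
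\[
\cB(u^{(k)})\le C_1\big(\ep_0+(2C_1C_2\ep_0)^{1+\nu/2}\big)\le2C_1\ep_0,
\]
provided that $\ep_0$ is small depending only on $d$ and $p$. By descending induction on $k$, we obtain $\cB(u)\le2C_1\ep_0$. Proposition \ref{long} now yields \eqref{ap1}--\eqref{ap3}. This proves Proposition \ref{apriori}, and with it Theorem \ref{main}. \qed

\end{document}
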